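\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title{Optimal dilation and Khinchin--Kahane inequalities for symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the optimal form of Borell's lemma (1974) for even measures: if $\mu$ is an even log-concave probability measure and $L$ is a closed symmetric convex set, then $1-\mu(tL)\le(1-\mu(L))^t$ for every $t\ge1$. We also prove the optimal version for convex bodies of a given dimension. In particular, the exponential measure and the cross-polytope satisfy the S-inequality for all symmetric convex sets. This determines the best constants in the Khinchin--Kahane inequality on symmetric convex bodies, in every dimension and for all exponents $-1<s<r<\infty$, along with the equality cases. By a different method, we find the best constants on the unit ball of $\ell_p^n$ for every $0<p\le2$. Among all seminorms, the extremizer is the absolute value of a coordinate.
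\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a random vector uniformly distributed on a convex body $K$ in $\R^n$ which is symmetric, meaning that $K=-K$. This paper concerns the least constant $C$ in the Khinchin--Kahane inequality
\begin{equation}\label{eq:KK}
\|\NN(X)\|_{L_r}\le C\,\|\NN(X)\|_{L_s},\qquad -1<s<r<\infty,
\end{equation}
where $\NN$ ranges over all seminorms on $\R^n$. Here $\|W\|_{L_r}=(\E|W|^r)^{1/r}$ and $\|W\|_{L_0}=\exp\E\log|W|$.

Slicing problems are an endpoint of the \emph{scalar} case $\NN=|\scal{a}{\cdot}|$ of \eqref{eq:KK}. Indeed, for a unit vector $a$,
\begin{equation}\label{eq:section}
\frac{\vol(K\cap a^\perp)}{\vol(K)}=\lim_{s\downarrow-1}\frac{1+s}{2}\,\E|\scal{a}{X}|^s,
\end{equation}
and on $\BB_p^n=\{x\in\R^n:\sum_j|x_j|^p\le1\}$ the second moment of $\scal{a}{X}$ does not depend on $a$. The case $r=2$, $s\downarrow-1$ therefore asks for the largest hyperplane section of $\BB_p^n$. This section was found by Ball \cite{Bal86} for the cube, by Meyer and Pajor \cite{MP88} for $1\le p\le2$, and by Eskenazis, Nayar and Tkocz \cite{ENT24} for $p>10^{15}$. Brazitikos and Eskenazis \cite{BE26} recently obtained the sharp dimension-free bound for all $p>2$.

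Optimal constants for arbitrary seminorms are much rarer. Lata\l a and Oleszkiewicz showed in \cite{LO94} that Szarek's $L_1$--$L_2$ inequality for random signs \cite{Sza76} holds for vector coefficients with the same constant, and in \cite{LO99} that the scalar case is extremal for Gaussian vectors. Kwapie\'n conjectured that for random signs the scalar case is extremal for all positive exponents. We prove the analogous statement for the class of all symmetric convex bodies, and separately for each ball $\BB_p^n$ with $p\le2$. The first of these results follows from a sharp inequality for distribution functions, with which we begin.

\subsection{Dilations}
Let $\mu$ be a probability measure on $\R^n$ with an even log-concave density.

\smallskip
\begin{center}
\emph{Question 1. Given the measure of a symmetric convex set $L$, how slowly can $\mu(tL)$ grow?}
\end{center}
\smallskip

Borell's lemma \cite{Bor74}, one of the basic tools of high-dimensional convexity, shows that $1-\mu(tL)$ decays exponentially. Lov\'asz and Simonovits \cite{LS93} used localization to obtain the bound
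\begin{equation}\label{eq:LS}
1-\mu(tL)\le\big(1-\mu(L)\big)^{\frac{t+1}{2}},\qquad t\ge1,
\end{equation}
and Gu\'edon \cite{Gue99} found its dimensional form; see also \cite{Fra09}. These results do not use the evenness of $\mu$, and without evenness they are optimal. Localization does not readily benefit from this assumption, because the needles it produces need not be symmetric.

For Gaussian measures, Question 1 is answered by the S-inequality of \cite{LO99}, which says that symmetric slabs grow most slowly. Nayar and Tkocz \cite{NT13,NT14} proved an S-inequality for the product measures with density proportional to $\exp(-\sum_j|x_j|^p)$, $0<p\le1$, under the additional assumption that $L$ is unconditional. Tsuji \cite{Tsu24} studied the infinitesimal version of the question and noted that \eqref{eq:LS} improves by a factor of two for even log-concave measures on the line. Our main result is the optimal bound in every dimension.

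\begin{theorem}\label{thm:dil}
Let $n\in\N$ and let $L$ be a closed symmetric convex set in $\R^n$.

\smallskip
\noindent{\rm(i)} For every probability measure $\mu$ on $\R^n$ with an even log-concave density and every $t\ge1$,
\begin{equation}\label{eq:dil-lc}
1-\mu(tL)\le\big(1-\mu(L)\big)^t.
\end{equation}
{\rm(ii)} For every symmetric convex body $K$ in $\R^n$ with $\vol(K\setminus L)>0$ and every $\lambda\in(0,1)$,
\begin{equation}\label{eq:dil-body}
\vol(K\setminus\lambda L)^{1/n}\ge\lambda\,\vol(K\setminus L)^{1/n}+(1-\lambda)\,\vol(K)^{1/n}.
\end{equation}
\end{theorem}

For example, let $X$ have law $\mu$, let $\NN$ be a nonzero seminorm and let $M$ be the median of $\NN(X)$. Then \eqref{eq:dil-lc} gives the optimal tail and small ball estimates
\[
\PP\{\NN(X)>tM\}\le2^{-t}\quad(t\ge1),\qquad \PP\{\NN(X)\le\lambda M\}\le1-2^{-\lambda}\quad(0<\lambda\le1).
\]
Coordinate slabs give equality in \eqref{eq:dil-lc} for the exponential measure and in \eqref{eq:dil-body} for $K=\BB_1^n$. We thus obtain the S-inequality for these two measures with no unconditionality assumption.

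\begin{corollary}\label{cor:S}
Let $\mu$ be either the measure with density $2^{-n}\exp(-\sum_j|x_j|)$ or the uniform probability measure on $\BB_1^n$. Let $L$ be a closed symmetric convex set and let $S=\{x:|x_1|\le a\}$ satisfy $\mu(L)=\mu(S)\in(0,1)$. Then $\mu(tL)\ge\mu(tS)$ for $t\ge1$, and $\mu(tL)\le\mu(tS)$ for $0<t\le1$.
\end{corollary}

\subsection{Moments}
We now return to inequality \eqref{eq:KK}.

\smallskip
\begin{center}
\emph{Question 2. Which bodies and which seminorms are extremal in \eqref{eq:KK}?}
\end{center}
\smallskip

That \eqref{eq:KK} holds with a constant depending only on $r$ and $s$ follows from Borell's lemma when $s>0$. It is due to Lata\l a \cite{Lat99} when $s=0$ and to Gu\'edon \cite{Gue99} when $s<0$. In the scalar case, the best constant over all symmetric bodies is classical, since Brunn's theorem reduces the question to one-dimensional inequalities of Berwald type (see \cite{MP89}). Theorem \ref{thm:dil} shows that this constant is valid for every seminorm. We write $\binom{n+r}{n}=\prod_{k=1}^n(1+\frac rk)$, and expressions at $r=0$ are defined by continuity.

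\begin{theorem}\label{thm:body}
Let $\NN$ be a nonzero seminorm on $\R^n$ and let $-1<s<r<\infty$. If $X$ is uniformly distributed on a symmetric convex body $K$, then
\begin{equation}\label{eq:mom-body}
\binom{n+r}{n}^{1/r}\|\NN(X)\|_{L_r}\le\binom{n+s}{n}^{1/s}\|\NN(X)\|_{L_s}.
\end{equation}
Equality holds if and only if $\NN=|\scal{a}{\cdot}|$ and $K=\mathrm{conv}\big((K\cap a^\perp)\cup\{v,-v\}\big)$ for some $a,v\in\R^n$. If $X$ has an even log-concave density, then
\begin{equation}\label{eq:mom-lc}
\frac{\|\NN(X)\|_{L_r}}{\Gamma(1+r)^{1/r}}\le\frac{\|\NN(X)\|_{L_s}}{\Gamma(1+s)^{1/s}},
\end{equation}
with equality for the exponential measure and $\NN(x)=|x_1|$.
\end{theorem}

In particular, Szarek's bound $\|\NN(X)\|_{L_2}\le\sqrt2\,\|\NN(X)\|_{L_1}$ holds for all even log-concave measures and all seminorms, and the constant $\sqrt2$ is again the best possible.

Theorem \ref{thm:body} settles Question 2 for $\BB_1^n$, and \cite{LO99} settles it for $\BB_2^n$. For the other balls $\BB_p^n$, moments of linear functionals were computed up to absolute factors in \cite{BGMN05}. For $p<2$, Eskenazis, Nayar and Tkocz \cite{ENT18} found the best scalar constants when one of the exponents equals $2$. Unconditional norms were treated in \cite{NT14} for $p\le1$. Our last theorem covers all seminorms and all exponents in the range $p\le2$.

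\begin{theorem}\label{thm:lp}
Fix $p\in(0,2]$ and $n\in\N$, and let $X=(X_1,\dots,X_n)$ be uniformly distributed on $\BB_p^n$. For every nonzero seminorm $\NN$ on $\R^n$ and all $-1<s<r<\infty$, we have
\begin{equation}\label{eq:mom-lp}
\frac{\|\NN(X)\|_{L_r}}{\|\NN(X)\|_{L_s}}\le\frac{\|X_1\|_{L_r}}{\|X_1\|_{L_s}}.
\end{equation}
The same holds if $X_1,\dots,X_n$ are independent with density proportional to $e^{-|x|^p}$.
\end{theorem}

Taking $\NN=|\scal{a}{\cdot}|$, $r=2$ and $s\downarrow-1$, we recover from \eqref{eq:section} the Meyer--Pajor inequality $\vol(\BB_p^n\cap a^\perp)\le\vol(\BB_p^{n-1})$. This also shows that the range of $p$ is exact. For $p>2$ and $n\ge2$, Ball's section orthogonal to $e_1+e_2$ has volume $2^{1/2-1/p}\vol(\BB_p^{n-1})$, so \eqref{eq:mom-lp} fails. We do not determine the best constants for $p>2$, and our methods do not apply to random signs.

\subsection{Methods}
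The two main proofs are independent of each other.

\smallskip
\noindent\emph{Dilations.} When $L$ is a polyhedron, its complement splits into convex cells, one beyond each facet. We match these with the cells of a partition of the whole space which have parallel walls and proportional measures. Because the walls are parallel, the Minkowski averages of matched cells are disjoint, and we can apply the Brunn--Minkowski inequality to each pair. Evenness allows us to place every new cell on the same side of the origin as its facet, which removes the loss in \eqref{eq:LS}. The partition comes from semi-discrete optimal transport \cite{AHA98}. The averaging is a discrete form of the addition of gradient maps in \cite{ADM99} and of the generalized geodesics in \cite[Section~9.2]{AGS08}. The new point is to place the base measure of this interpolation on the \emph{normals} of $L$.

\smallskip
\noindent\emph{The balls $\BB_p^n$.} As in \cite{ENT18}, we write a variable with density proportional to $e^{-|x|^p}$ as $e^Zg$, where $g$ is Gaussian and $Z$ is independent of $g$. The Gaussian S-inequality handles the factors $g$. What remains is a function of $Z_1,\dots,Z_n$, which is convex by the B-theorem of \cite{CFM04}. The variable $Z$ is infinitely divisible and has only negative jumps, so convexity controls the increments in Wu's logarithmic Sobolev inequality \cite{Wu00}. That inequality is an equality for exponentials of linear functions, which is why Herbst's argument yields the optimal constant.

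\section{Preliminaries}

A nonzero seminorm satisfies $|\scal{a}{x}|\le\NN(x)\le C|x|$ for some $a\ne0$ and $C<\infty$, and its level sets are Lebesgue null. Consequently, for all random vectors $X$ in the statements above, $\NN(X)$ has a continuous distribution function and finite moments of every order $r>-1$.

\subsection{Concavity of measures}
For $\lambda\in(0,1)$ and $x,y>0$, put
\[
M_\kappa^\lambda(x,y)\eqdef\big(\lambda x^\kappa+(1-\lambda)y^\kappa\big)^{1/\kappa}\quad(\kappa>0),\qquad M_0^\lambda(x,y)\eqdef x^\lambda y^{1-\lambda}.
\]
We shall use the inequality
\begin{equation}\label{eq:BM}
\mu\big(\lambda A+(1-\lambda)B\big)\ge M_\kappa^\lambda\big(\mu(A),\mu(B)\big)
\end{equation}
for open convex sets $A,B$ of positive measure. It holds with $\kappa=0$ when $\mu$ has a log-concave density, by the Pr\'ekopa--Leindler inequality \cite{Pre73}. It holds with $\kappa=1/n$ when $\mu$ is uniform on a convex body $K\subset\R^n$, by the Brunn--Minkowski inequality applied to $A\cap K$ and $B\cap K$.

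\subsection{Gaussian inequalities}
Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. For $z,x\in\R^n$, write $e^zx=(e^{z_1}x_1,\dots,e^{z_n}x_n)$. The next two results are needed only for Theorem \ref{thm:lp}.

\begin{theorem}[Lata\l a--Oleszkiewicz, \cite{LO99}]\label{thm:LO}
If $L\subset\R^n$ is a closed symmetric convex set and $\gamma_n(L)=\gamma_1([-a,a])$, then $\gamma_n(\lambda L)\le\gamma_1([-\lambda a,\lambda a])$ for every $\lambda\in(0,1)$.
\end{theorem}

\begin{theorem}[Cordero-Erausquin--Fradelizi--Maurey, \cite{CFM04}]\label{thm:CFM}
If $L\subset\R^n$ is a symmetric convex set, then $z\mapsto\gamma_n(e^zL)$ is log-concave on $\R^n$.
\end{theorem}

\subsection{Probabilistic representation by a Poisson process}\label{sec:poisson}
Fix $p\in(0,2)$ and define, for $t>0$,
\begin{equation}\label{eq:w}
w(t)\eqdef te^{-t}\Big(\frac1{1-e^{-pt}}-\frac1{1-e^{-2t}}\Big)=e^{-t}\int_p^2\Big(\frac{t}{2\sinh(\alpha t/2)}\Big)^2\dd\alpha.
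\end{equation}
The second expression shows that $w$ is positive and decreasing, and that $w(t)\le(\frac1p-\frac12)e^{-t}$. Let $m$ be the measure on $(0,\infty)$ with density $w(t)/t^2$.

Let $\eta$ be a Poisson process on $\{1,\dots,n\}\times(0,\infty)$ whose intensity is the product of the counting measure and $m$. For a constant $b\in\R$, set
\begin{equation}\label{eq:Z}
Z_j\eqdef b-\lim_{k\to\infty}\bigg(\sum_{(j,t)\in\eta,\ t>1/k}t-\int_{1/k}^\infty t\dd m(t)\bigg),\qquad j=1,\dots,n.
\end{equation}
The limit exists almost surely, since the sequence is a martingale with variance at most $\int_0^\infty w$. The variables $Z_j$ are i.i.d., and adding a point $(j,t)$ to $\eta$ changes $Z=(Z_1,\dots,Z_n)$ into $Z-te_j$. By the L\'evy--Khinchin formula,
\begin{equation}\label{eq:Lambda}
\Lambda(r)\eqdef\log\E e^{rZ_1}=br+\int_0^\infty(e^{-rt}-1+rt)\dd m(t),\qquad r>-1.
\end{equation}

\begin{proposition}\label{prop:rep}
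Let $G$ be a standard Gaussian vector in $\R^n$, independent of $Z$. For a suitable choice of $b$, the coordinates of $e^ZG$ are independent with density proportional to $e^{-|x|^p}$.
\end{proposition}

\begin{proof}
Let $Y$ have density proportional to $e^{-|x|^p}$. For $r>-1$, put
\[
\widetilde\Lambda(r)\eqdef\log\frac{\E|Y|^r}{\E|G_1|^r}=\log\frac{\Gamma(\frac{r+1}p)}{\Gamma(\frac1p)}-\log\frac{2^{r/2}\Gamma(\frac{r+1}2)}{\Gamma(\frac12)}.
\]
The formula $(\log\Gamma)''(x)=\int_0^\infty\frac{te^{-xt}}{1-e^{-t}}\dd t$ gives $\widetilde\Lambda''(r)=\int_0^\infty e^{-rt}w(t)\dd t=\Lambda''(r)$. Both $\widetilde\Lambda$ and $\Lambda$ vanish at $0$, so they coincide if $b=\widetilde\Lambda'(0)$. Then $\log|Y|$ and $Z_1+\log|G_1|$ have the same moment generating function near $0$, and hence the same law. Since $Y$ and $e^{Z_1}G_1$ are symmetric, they also have the same law.
\end{proof}

We fix this value of $b$. For a positive random variable $F$, write $\Ent(F)=\E F\log F-\E F\log\E F$.

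\begin{theorem}[Wu, \cite{Wu00}]\label{thm:Wu}
Let $\eta$ be a Poisson process with $\sigma$-finite intensity $\nu$, and let $F=F(\eta)$ be positive and integrable. Writing $F_\omega=F(\eta+\delta_\omega)$, we have
\[
\Ent(F)\le\E\int\Big(F_\omega\log\frac{F_\omega}{F}-F_\omega+F\Big)\dd\nu(\omega).
\]
\end{theorem}

\subsection{A technical lemma}
Dilation inequalities imply moment comparisons by a standard crossing argument, which in the Gaussian case is credited to Szarek in \cite{LO99}. We include a proof that covers negative exponents and the equality case.

\begin{lemma}\label{lm:cross}
Let $W$ and $W_0$ be positive random variables with continuous distribution functions and finite moments of all orders greater than $-1$. Suppose that $H(a)\eqdef\PP\{W_0>a\}$ is strictly decreasing on $I\eqdef\{a>0:H(a)>0\}$, and that for all $t>0$, $a\in I$ and $\lambda\in(0,1)$,
\begin{equation}\label{eq:star}
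\PP\{W>t\}=H(a)\quad\Longrightarrow\quad\PP\{W>\lambda t\}\ge H(\lambda a).
\end{equation}
Then $\|W\|_{L_r}/\|W\|_{L_s}\le\|W_0\|_{L_r}/\|W_0\|_{L_s}$ for $-1<s<r$. Equality holds if and only if $W$ has the law of a constant multiple of $W_0$.
\end{lemma}

\begin{proof}
The hypothesis is invariant under scaling of $W$, so assume that $\|W\|_{L_s}=\|W_0\|_{L_s}$. For $a\in I$, let
\[
\varphi(a)\eqdef\max\big\{t>0:\PP\{W>t\}\ge H(a)\big\}.
\]
This function is increasing and $\PP\{W>\varphi(a)\}=H(a)$. As $H(W_0)$ is uniform on $(0,1)$, the variable $\varphi(W_0)$ has the law of $W$. By \eqref{eq:star}, $\varphi(\lambda a)\ge\lambda\varphi(a)$, so $\varphi(a)/a$ is nonincreasing.

If this ratio is identically $1$, then $W$ and $W_0$ have the same law. Otherwise, our normalization forces it to take values on both sides of $1$. Thus there is $a_0\in I$ with $\varphi(a)>a$ for $a<a_0$ and $\varphi(a)\le a$ for $a>a_0$. Since $\varphi$ is increasing, $\varphi(a)$ always lies between $a$ and $a_0$. Consider
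\[
h(x)\eqdef\frac{x^r}{r}-a_0^{r-s}\frac{x^s}{s},\qquad x>0,
\]
where $x^0/0$ stands for $\log x$. Since $h'(x)=x^{s-1}(x^{r-s}-a_0^{r-s})$, we have $h(\varphi(a))\le h(a)$ on $I$, with strict inequality for $a<a_0$. Hence $\E h(W)<\E h(W_0)$. The terms of order $s$ cancel, and we get $\|W\|_{L_r}<\|W_0\|_{L_r}$.
\end{proof}

\section{Symmetric convex bodies}

In this section, $\mu$ is a probability measure on $\R^n$ with an even log-concave density. This includes the uniform measure on a symmetric convex body.

\subsection{Ancillary results}
Let $(u_j)_{j\in J}$ be a finite nonempty family of nonzero vectors in $\R^n$ such that $u_i\ne\pm u_j$ for $i\ne j$. For $c\in\R^J$ and $j\in J$, consider the open convex set
\begin{equation}\label{eq:cells}
B_j(c)\eqdef\big\{y\in\R^n:\ \scal{u_j}{y}>0\ \text{ and }\ \scal{u_j}{y}-c_j>|\scal{u_i}{y}|-c_i\ \text{ for all }i\in J\setminus\{j\}\big\}.
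\end{equation}
For fixed $c$, the $2|J|$ sets $\pm B_j(c)$ are pairwise disjoint. They cover $\R^n$ up to a subset of finitely many hyperplanes, of the form $\scal{u_j}{y}=0$ or $\scal{\pm u_i\pm u_j}{y}=c_i-c_j$. By the triangle inequality,
\begin{equation}\label{eq:add}
\lambda B_j(0)+(1-\lambda)B_j(c)\subseteq B_j\big((1-\lambda)c\big),\qquad\lambda\in(0,1).
\end{equation}
The measures of the cells can be prescribed, by a symmetric version of the variational argument of \cite{AHA98}.

\begin{lemma}\label{lm:cells}
Let $(\beta_j)_{j\in J}$ be positive numbers with sum $1$. Then there exists $c\in\R^J$ such that $\mu(B_j(c))=\beta_j/2$ for every $j\in J$.
\end{lemma}

\begin{proof}
Since $\mu$ has a finite first moment, the function
\[
\Theta(c)\eqdef\int_{\R^n}\max_{j\in J}\big(|\scal{u_j}{y}|-c_j\big)\dd\mu(y)+\sum_{j\in J}\beta_jc_j
\]
is finite and Lipschitz on $\R^J$. It does not change when the same constant is added to all the $c_j$. If $\min_jc_j=0$, the integrand is nonnegative, and so $\Theta(c)\ge\sum_j\beta_jc_j$. As all the $\beta_j$ are positive, $\Theta$ attains its minimum at some $c$.

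For almost every $y$, the maximum in the integrand is attained at a single index. We may therefore differentiate under the integral by dominated convergence, which gives
\[
0=\partial_j\Theta(c)=\beta_j-\mu\big(B_j(c)\big)-\mu\big(-B_j(c)\big).
\]
The last two measures are equal because $\mu$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dil}}
Suppose that $\mu$ satisfies \eqref{eq:BM} with some $\kappa\ge0$. We shall prove that, whenever $\mu(L)<1$ and $\lambda\in(0,1)$,
\begin{equation}\label{eq:goal}
1-\mu(\lambda L)\ge M_\kappa^\lambda\big(1-\mu(L),1\big).
\end{equation}
For the uniform measure on $K$ and $\kappa=1/n$, this is \eqref{eq:dil-body}. Inequality \eqref{eq:dil-lc} is trivial if $t=1$ or $\mu(tL)=1$. In the remaining cases it is \eqref{eq:goal} for the set $tL$, with $\kappa=0$ and $\lambda=1/t$.

The set $L$ is an intersection of countably many slabs $\{x:|\scal{u}{x}|\le1\}$, as one sees by letting $u$ run through a dense sequence in the polar of $L$. By continuity of $\mu$ along decreasing sequences of sets, it suffices to treat
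\[
L=\big\{x\in\R^n:\ |\scal{u_j}{x}|\le1\ \text{ for }j=1,\dots,k\big\}.
\]
After discarding zero vectors and repetitions, we may assume that $u_j\ne0$ and $u_i\ne\pm u_j$ for $i\ne j$.

Put $\delta\eqdef1-\mu(L)>0$ and consider the open convex sets
\[
A_j\eqdef\big\{x\in\R^n:\ \scal{u_j}{x}>1\ \text{ and }\ \scal{u_j}{x}>|\scal{u_i}{x}|\ \text{ for all }i\ne j\big\}.
\]
The sets $\pm A_j$ partition the complement of $L$ up to a null set, so $\delta=2\sum_j\mu(A_j)$. Let $J=\{j:\mu(A_j)>0\}$ and form the cells \eqref{eq:cells} from the family $(u_j)_{j\in J}$. Lemma \ref{lm:cells} with $\beta_j=2\mu(A_j)/\delta$ provides $c\in\R^J$ such that
\begin{equation}\label{eq:match}
\mu\big(B_j(c)\big)=\frac{\beta_j}{2},\qquad\mu(A_j)=\delta\,\frac{\beta_j}{2},\qquad j\in J.
\end{equation}
Define
\[
C_j\eqdef\lambda A_j+(1-\lambda)B_j(c),\qquad j\in J.
\]
These sets have two properties.

\smallskip
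\noindent$\bullet$ \emph{The sets $\pm C_j$ are pairwise disjoint.} Indeed, $A_j\subseteq B_j(0)$, so \eqref{eq:add} gives $C_j\subseteq B_j((1-\lambda)c)$.

\smallskip
\noindent$\bullet$ \emph{The sets $\pm C_j$ do not meet $\lambda L$.} Indeed, $\scal{u_j}{\cdot}$ exceeds $1$ on $A_j$ and is positive on $B_j(c)$, so it exceeds $\lambda$ on $C_j$.

\smallskip
\noindent Combining these with \eqref{eq:BM}, \eqref{eq:match} and the homogeneity of $M_\kappa^\lambda$, we conclude that
\[
1-\mu(\lambda L)\ge2\sum_{j\in J}\mu(C_j)\ge2\sum_{j\in J}M_\kappa^\lambda\Big(\delta\frac{\beta_j}2,\frac{\beta_j}2\Big)=M_\kappa^\lambda(\delta,1)\sum_{j\in J}\beta_j=M_\kappa^\lambda(\delta,1).
\]
This is \eqref{eq:goal}.\hfill$\Box$

\subsection{Proofs of Corollary \ref{cor:S} and Theorem \ref{thm:body}}
Let $H_0(a)=e^{-a}$ and $H_{1/n}(a)=(1-a)_+^n$ for $a\ge0$. These are the tail functions of $|x_1|$ under the exponential measure and under the uniform measure on $\BB_1^n$, respectively. In both cases, $M_\kappa^\lambda(H_\kappa(a),1)=H_\kappa(\lambda a)$ whenever $H_\kappa(a)>0$. Thus \eqref{eq:goal} reads
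\begin{equation}\label{eq:goal-H}
1-\mu(L)=H_\kappa(a)>0\quad\Longrightarrow\quad1-\mu(\lambda L)\ge H_\kappa(\lambda a),\qquad\lambda\in(0,1).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:S}]
The case $t<1$ is \eqref{eq:goal-H}. Suppose that $\mu(tL)<\mu(tS)$ for some $t>1$. Then $1-\mu(tL)=H_\kappa(a')>0$ for some $a'<ta$. Applying \eqref{eq:goal-H} to $tL$ with $\lambda=1/t$ gives $1-\mu(L)\ge H_\kappa(a'/t)>H_\kappa(a)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:body}]
Let $W=\NN(X)$ and let $W_0$ have tail function $H_\kappa$. Applied to $L=\{\NN\le t\}$, implication \eqref{eq:goal-H} is the hypothesis \eqref{eq:star} of Lemma \ref{lm:cross}. We have $\E W_0^r=\binom{n+r}{n}^{-1}$ for $\kappa=1/n$ and $\E W_0^r=\Gamma(1+r)$ for $\kappa=0$. This proves \eqref{eq:mom-body} and \eqref{eq:mom-lc}. In each of the stated equality cases, $W$ has the law of a multiple of $W_0$, so equality holds.

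Conversely, assume equality in \eqref{eq:mom-body}. By Lemma \ref{lm:cross}, $\PP\{W>t\}=(1-t/\tau)_+^n$ for some $\tau>0$. If the kernel of $\NN$ had codimension at least two, we would have $\PP\{W\le t\}=O(t^2)$ as $t\to0$, which is not the case. Hence $\NN=|\scal{a}{\cdot}|$, and by scaling we may assume that $|a|=1$. The formula for the tail of $W$ now shows that $\vol(K\cap a^\perp)=\frac{n}{2\tau}\vol(K)$ and that $\scal{a}{v}=\tau$ for some $v\in K$. The double cone with base $K\cap a^\perp$ and apexes $\pm v$ lies in $K$ and has volume $\frac{2\tau}{n}\vol(K\cap a^\perp)=\vol(K)$. It is therefore equal to $K$.
\end{proof}

\section{The balls $\BB_p^n$}

\subsection{Ancillary results}
Call a function $\zeta:\R^n\to\R$ \emph{admissible} if it is convex, nondecreasing in each coordinate, and satisfies
\begin{equation}\label{eq:shift}
\zeta(z_1+h,\dots,z_n+h)=\zeta(z)+h,\qquad z\in\R^n,\ h\in\R.
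\end{equation}
Such functions arise when we integrate out the Gaussian factor in Proposition \ref{prop:rep}.

\begin{lemma}\label{lm:gauss}
Let $\NN$ be a nonzero seminorm and $G$ a standard Gaussian vector in $\R^n$. For $r\in(-1,\infty)\setminus\{0\}$, the function $\zeta_r(z)\eqdef\log\|\NN(e^zG)\|_{L_r}$ is admissible. Moreover, for nonzero exponents $-1<s<r$,
\begin{equation}\label{eq:gauss}
e^{\zeta_r(z)}\le\frac{\|G_1\|_{L_r}}{\|G_1\|_{L_s}}\,e^{\zeta_s(z)},\qquad z\in\R^n.
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:gauss} follows from Theorem \ref{thm:LO} and Lemma \ref{lm:cross} with $W=\NN(e^zG)$ and $W_0=|G_1|$. Property \eqref{eq:shift} is the homogeneity of $\NN$. For the other two properties, let $L=\{\NN\le1\}$ and
\[
V(u,z)\eqdef\PP\big\{\log\NN(e^zG)\le u\big\}=\gamma_n\big(e^{(u-z_1,\dots,u-z_n)}L\big).
\]
Increasing a coordinate of $z$ amounts, in law, to adding an independent Gaussian vector to $e^zG$. Translating a symmetric convex set does not increase its measure under a centered Gaussian law \cite{And55}. Hence $V$ is nonincreasing in each $z_j$, and $\zeta_r$ is nondecreasing in each $z_j$.

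By Theorem \ref{thm:CFM}, $V$ is log-concave on $\R^{n+1}$. If $r<0$, then
\[
e^{r\zeta_r(z)}=|r|\int_\R e^{ru}V(u,z)\dd u
\]
is log-concave by Pr\'ekopa's theorem on marginals \cite{Pre73}, so $\zeta_r$ is convex. If $r>0$, consider the quantiles $Q_\alpha(z)=\min\{u:V(u,z)\ge\alpha\}$ for $\alpha\in(0,1)$. The epigraph of $Q_\alpha$ is the convex set $\{V\ge\alpha\}$, so $Q_\alpha$ is convex. By H\"older's inequality,
\[
e^{r\zeta_r(z)}=\int_0^1e^{rQ_\alpha(z)}\dd\alpha
\]
is log-convex, and again $\zeta_r$ is convex.
\end{proof}

Now fix $p\in(0,2)$ and use the notation of Section \ref{sec:poisson}. Let $\Psi(x)\eqdef1-(1+x)e^{-x}$. Since $\Psi(0)=0$ and $\Psi'(x)=xe^{-x}$, this function is nonnegative and increases with $|x|$ on each half-line. By \eqref{eq:Lambda},
\begin{equation}\label{eq:D}
D(r)\eqdef\frac{\Ent(e^{rZ_1})}{\E e^{rZ_1}}=r\Lambda'(r)-\Lambda(r)=\int_0^\infty\Psi(rt)\dd m(t),\qquad r>-1.
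\end{equation}

\begin{lemma}\label{lm:D}
For every $r>-1$ and $\theta\in[0,1]$, we have $D(\theta r)\le\theta D(r)$.
\end{lemma}

\begin{proof}
For $r\le0$, this follows from \eqref{eq:D}, because $\Psi$ is convex on $(-\infty,0]$ and $\Psi(0)=0$. For $r>0$, the substitution $x=rt$ gives
\[
\frac{D(r)}{r}=\int_0^\infty\frac{\Psi(x)}{x^2}\,w\Big(\frac xr\Big)\dd x.
\]
This is nondecreasing in $r$, since $w$ is decreasing by \eqref{eq:w}.
\end{proof}

The following proposition is the main step of the proof.

\begin{proposition}\label{prop:main}
If $\zeta$ is admissible, then $r\mapsto\|e^{\zeta(Z)}\|_{L_r}/\|e^{Z_1}\|_{L_r}$ is nonincreasing on $(-1,\infty)$.
\end{proposition}

\begin{proof}
Monotonicity and \eqref{eq:shift} give $\min_jz_j\le\zeta(z)-\zeta(0)\le\max_jz_j$. Thus $\E e^{r\zeta(Z)}$ is finite for $r>-1$, and is a smooth function of $r$ in this range. Fix $r\ne0$ and put $F=e^{r\zeta(Z)}$. Direct differentiation gives
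\[
\frac{\mathrm d}{\mathrm dr}\log\frac{\|e^{\zeta(Z)}\|_{L_r}}{\|e^{Z_1}\|_{L_r}}=\frac1{r^2}\Big(\frac{\Ent(F)}{\E F}-D(r)\Big).
\]
The ratio of norms is continuous at $r=0$, so it suffices to show that $\Ent(F)\le D(r)\,\E F$.

Let $d_j(z,t)\eqdef\zeta(z)-\zeta(z-te_j)$. Adding the point $(j,t)$ to $\eta$ multiplies $F$ by $e^{-rd_j(Z,t)}$. Hence Theorem \ref{thm:Wu} yields
\begin{equation}\label{eq:use-Wu}
\Ent(F)\le\E\bigg[F\sum_{j=1}^n\int_0^\infty\Psi\big(rd_j(Z,t)\big)\dd m(t)\bigg].
\end{equation}
Fix $z\in\R^n$ and let $\theta$ be a subgradient of $\zeta$ at $z$. Monotonicity gives $\theta_j\ge0$, and \eqref{eq:shift} gives $\sum_j\theta_j=1$. By monotonicity and convexity,
\[
0\le d_j(z,t)\le\theta_jt,\qquad t>0.
\]
Therefore $\Psi(rd_j(z,t))\le\Psi(r\theta_jt)$ for either sign of $r$. Using \eqref{eq:D} and Lemma \ref{lm:D}, we get
\[
\sum_{j=1}^n\int_0^\infty\Psi\big(rd_j(z,t)\big)\dd m(t)\le\sum_{j=1}^nD(\theta_jr)\le\sum_{j=1}^n\theta_jD(r)=D(r).
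\]
Substituting this bound in \eqref{eq:use-Wu} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lp}}
Writing $e^{-\sum_j|x_j|^p}=\int_0^\infty\mathbf 1_{\tau^{1/p}\BB_p^n}(x)\,e^{-\tau}\dd\tau$, we obtain
\[
\int_{\R^n}\NN(x)^re^{-\sum_j|x_j|^p}\dd x=\Gamma\Big(1+\frac{n+r}{p}\Big)\int_{\BB_p^n}\NN(x)^r\dd x,\qquad r>-1.
\]
The factor on the right does not depend on the seminorm, so it affects both sides of \eqref{eq:mom-lp} in the same way. We may thus assume that $X$ has independent coordinates with density proportional to $e^{-|x|^p}$. By continuity, we may also assume that $r$ and $s$ are nonzero.

For $p=2$, the claim is \eqref{eq:gauss}. For $p<2$, we take $X=e^ZG$ as in Proposition \ref{prop:rep}. Conditioning on $Z$ gives $\|\NN(X)\|_{L_r}=\|e^{\zeta_r(Z)}\|_{L_r}$, and likewise for $s$. We first apply \eqref{eq:gauss}, and then Proposition \ref{prop:main} to the admissible function $\zeta_s$. This gives
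\[
\|\NN(X)\|_{L_r}\le\frac{\|G_1\|_{L_r}}{\|G_1\|_{L_s}}\,\|e^{\zeta_s(Z)}\|_{L_r}\le\frac{\|G_1\|_{L_r}}{\|G_1\|_{L_s}}\cdot\frac{\|e^{Z_1}\|_{L_r}}{\|e^{Z_1}\|_{L_s}}\,\|e^{\zeta_s(Z)}\|_{L_s}=\frac{\|X_1\|_{L_r}}{\|X_1\|_{L_s}}\,\|\NN(X)\|_{L_s},
\]
which is \eqref{eq:mom-lp}.\hfill$\Box$

\end{document}
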